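# Dense rational points on a surface of shtukas without isotrivial curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$, we construct a smooth projective surface of general type over a global function field of characteristic $p$ whose rational points are Zariski dense, although it receives no non-constant rational map, separable or not, from an abelian variety or from a variety defined over $\overline{\mathbb F}_p$. Thus Lang's conjecture fails in characteristic $p$ even when all inseparable images of such varieties are allowed as exceptions. The surface is a moduli space of shtukas, and its rational points form finitely many orbits of a partial Frobenius morphism.

## Introduction

Let $K$ be a global function field of characteristic $p$ and let $Y$ be a projective variety over $K$. We call a variety over $\overline K$ *constant* if it is the base change of a variety over $\overline{\mathbb F}_p$.

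Abelian varieties and constant varieties can have infinitely many rational points. A principle going back to Lang [Lan, p. 781] says that there is no other source. Gillet and Rössler [GR, Conjecture 1.1] conjecture, in every characteristic, that a variety of general type with dense rational points is dominated by a constant variety. Xie and Yuan [XY] give a finer formulation in characteristic $0$; see [Xie] for recent progress.

In characteristic $p$ the exact wording is delicate. An inseparable image of an abelian variety can be of general type, and an inseparable image of a constant variety need not be constant. The following weak form of the principle is insensitive to these phenomena.

> **(L)** If $Y(K)$ is infinite, then $Y_{\overline K}$ receives a non-constant rational map from an abelian variety or from a constant variety.

Statement (L) holds for curves (Samuel [Sam]), for subvarieties of abelian varieties (Hrushovski [Hru], after Abramovich and Voloch [AV1]), and for smooth varieties with ample cotangent bundle [GR]. The counterexamples to uniformity in characteristic $p$ found in [AV2] and [CUV] are compatible with it.

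We show that (L) is false for every $p$.

**Theorem A** (Theorem 4.2.2). *For every prime $p$, there exist a global function field $K$ of characteristic $p$ and a smooth projective geometrically connected surface $Y$ over $K$ with the following properties.*

1. *The canonical bundle of $Y$ is ample, and its cotangent bundle is nef and big.*
2. *Every rational map to $Y_{\overline K}$ from an abelian variety or from a constant variety is constant.*
3. *For every non-constant morphism $f:C\to Y_{\overline K}$ from a smooth projective connected curve, the Kodaira–Spencer class of $Y$ has non-zero image in $H^1(C,f^*T_Y)$.*
4. *$Y(K)$ is Zariski dense in $Y$.*

The points remain dense over $K\overline{\mathbb F}_p$. So the conjecture of [GR] is false, and it cannot be repaired by excluding further images of abelian or constant varieties. Moreover, "ample" cannot be weakened to "nef and big" in the theorem of [GR]. Nothing here bears on characteristic $0$.

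We also describe all the rational points of this surface.

**Theorem B** (Theorem 5.2.2). *The surface $Y$ has a purely inseparable $K$-endomorphism $\Phi_Y$ such that, for every finite separable extension $K'$ of $K$, the set $Y(K')$ is a finite union of forward orbits of $\Phi_Y$. The number of points of $Y(K')$ of logarithmic height at most $T$ is $c\log T+O(1)$, for some $c>0$ depending on $K'$.*

In Section 1, we define a projective surface $Z$ classifying shtukas for a quaternion algebra; $Y$ will be one of its components. One leg $\theta$ is the generic point of $\mathbb P^1$, and the other leg $w$ is an $\mathbb F_p$-point. Since Frobenius fixes $w$, the partial Frobenius morphism at $w$ is an endomorphism of $Z$ over the function field. The cotangent bundle of $Z$ is a sum $L_\theta\oplus L_w$ of two line bundles. These structures have well-known counterparts on Hilbert modular surfaces modulo $p$ (see [GS]), but those surfaces are constant.

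In Section 2, we prove that $L_\theta$ has positive degree on every curve. The point is that the Frobenius orbit of $\theta$ is infinite, so it leaves the finite set where a family of vector bundles is unstable. The device of moving a generic leg by Frobenius into a given open set appears, for cohomology sheaves, in [VL, Propositions 8.31 and 8.32] and [Xue, Section 1.4].

In Section 3, we deduce properties 2 and 3. In Section 4, we find a rational point with dense orbit. In Section 5, we prove Theorem B by the method of Grauert [Gra] and Samuel [Sam].

## 1. A surface of shtukas with one constant leg

We recall the moduli space in 1.1, compute its tangent bundle in 1.2 and define its endomorphism in 1.3.

### 1.1. Reminders on $\mathcal D$-shtukas

**1.1.1.** Let $X=\mathbb P^1_{\mathbb F_p}$, with coordinate $t$, and let $w$ be the point $t=0$. For a scheme $S$ over $\mathbb F_p$, we write $\operatorname{Frob}$ for its absolute Frobenius. We write $\tau$ for the functor $(\mathrm{Id}_X\times\operatorname{Frob})^*$ on sheaves over $X\times S$.

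Let $R$ be a finite set of closed points of $X$, of even cardinality at least $4$, containing $\infty$ but not $w$. Put $X^\circ=X\smallsetminus R$. Let $D$ be the quaternion algebra over $\mathbb F_p(t)$ ramified exactly at $R$, and let $\mathcal D$ be a maximal $\mathcal O_X$-order in $D$. Let $N$ be a non-empty finite subscheme of $X^\circ\smallsetminus\{w\}$.

**1.1.2.** Let $x,y:S\to X^\circ\smallsetminus N$ be two morphisms. A *shtuka* over $S$ with zero $x$ and pole $y$ is a diagram
$$E\xrightarrow{\ j\ }E'\xleftarrow{\ \varphi\ }\tau E$$
of injective maps between locally free right $\mathcal D\boxtimes\mathcal O_S$-modules of rank one. The cokernels of $\varphi$ and $j$ are required to be vector bundles of rank $2$ on the graphs of $x$ and $y$ respectively. A *level structure* is a trivialization of the $\mathcal D$-module $E$ over $N\times S$ which is compatible with $j^{-1}\varphi$.

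We identify a shtuka with its twist by $\mathcal O_X(w)$. Equivalently, we require $0\le\deg E<4$ on the fibres over $S$. Let $\operatorname{Cht}_N$ be the resulting stack of shtukas with level structure.

**Theorem 1.1.3** ([LL, Chapter I], [Lau, Theorem A]). *The stack $\operatorname{Cht}_N$ is a Deligne–Mumford stack, smooth and proper of relative dimension $2$ over $(X^\circ\smallsetminus N)^2$. For $N\subset N'$, the morphism $\operatorname{Cht}_{N'}\to\operatorname{Cht}_N$ is finite, étale and surjective over $(X^\circ\smallsetminus N')^2$.* ∎

In our case Lau's criterion for properness reads $\sum_{v\in R}\frac12>1$, which explains the hypothesis on $R$.

**1.1.4.** The stack $\operatorname{Cht}_N$ is not empty: take $x=y$, $E=\mathcal D\boxtimes\mathcal O_S$ and $j=\varphi$. Since it is smooth and proper over a connected base, none of its fibres is empty. From now on we take $N$ so large that its points have no non-trivial automorphism. This is possible because the bundles $E$ form a bounded family.

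By Tsen's theorem, $D$ splits over $\kappa(t)$ for some finite field $\kappa$. The ring $\mathcal O(X^\circ_\kappa)$ is principal, so we can fix an isomorphism $\mathcal D|_{X^\circ_\kappa}\simeq M_2(\mathcal O)$.

Let $K_0=\kappa(\theta)$, with $\theta$ an indeterminate. We identify points of $X^\circ$ with their $t$-coordinates, so that $\theta\in X^\circ(K_0)$. Let $Z$ be the fibre of $\operatorname{Cht}_N$ with zero $\theta$ and pole $w$. It is a smooth proper algebraic space of pure dimension $2$ over $K_0$, hence a projective surface. It may be disconnected.

We fix an algebraic closure $k$ of $K_0$.

**1.1.5.** Let $e=\operatorname{diag}(1,0)\in\mathcal D(X^\circ_\kappa)$. For a point of $Z(S)$, put $\mathcal E=Ee$ and $\mathcal E'=E'e$. These are vector bundles of rank $2$ on $X^\circ\times S$. By Morita equivalence, $E\simeq\mathcal E^{\oplus2}$ there, and modifications of $E$ at points of $X^\circ$ correspond to modifications of $\mathcal E$.

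The idempotents $e$ and $\tau(e)$ are conjugate in $M_2(\mathcal O(X^\circ_\kappa))$. We fix a conjugating matrix, which identifies $(\tau E)e$ with $\tau\mathcal E$. We obtain
$$\mathcal E\xrightarrow{\ j\ }\mathcal E'\xleftarrow{\ \varphi\ }\tau\mathcal E,$$
where the cokernels are line bundles on $\{t=0\}$ and $\{t=\theta\}$ respectively.

A subscript $x$ will denote restriction to $\{t=x\}\simeq S$. Suppose that $S$ is a $k$-scheme and $x\in X^\circ(k)$. Then $(\tau\mathcal E)_{x^p}=\operatorname{Frob}^*\mathcal E_x$, hence
$$\mathcal E_{x^p}\simeq\operatorname{Frob}^*\mathcal E_x\qquad\text{if }x^p\notin\{0,\theta\}.\tag{1.1}$$
The points $\theta_n=\theta^{p^n}$, for $n\in\mathbb Z$, are pairwise distinct. So for $n\ge1$ we have
$$\mathcal E_{\theta_n}\simeq(\operatorname{Frob}^n)^*\mathcal E_\theta,\qquad(\tau\mathcal E)_\theta\simeq(\operatorname{Frob}^n)^*\mathcal E_{\theta_{-n}}.\tag{1.2}$$

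**1.1.6.** We identify $\mathcal E$ with $\mathcal E'$ near $\theta$, and $\mathcal E'$ with $\tau\mathcal E$ near $w$. Then $\mathcal E$ is obtained from $\tau\mathcal E$ by two elementary modifications. They are determined by the line subbundles
$$\ell_\theta=\operatorname{Ker}\varphi_\theta\subset(\tau\mathcal E)_\theta,\qquad\ell_w=\operatorname{Im}j_w\subset(\tau\mathcal E)_w.$$
For $x\in\{\theta,w\}$, we define line bundles on $Z$ by
$$T_x=\mathcal Hom\big(\ell_x,(\tau\mathcal E)_x/\ell_x\big),\qquad L_x=T_x^{-1}.$$

### 1.2. The tangent bundle

**1.2.1.** Let $\mathcal T$ be the sheaf of $\mathbb F_p$-derivations of $\mathcal O_Z$. The map $\xi\mapsto\xi(\theta)$ gives an exact sequence
$$0\to T_{Z/K_0}\to\mathcal T\to\mathcal O_Z\to0,$$
whose class is the Kodaira–Spencer class of $Z$.

Let $J\to Z$ be the $T_\theta$-torsor which classifies the lifts of $\ell_\theta$ to a line subbundle of $\tau\mathcal E$ over the subscheme $\{(t-\theta)^2=0\}$.

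**Proposition 1.2.2.** *There is a decomposition $\mathcal T=\mathcal T_\theta\oplus T_w$ in which $T_w$ kills $\theta$ and $\mathcal T_\theta$ is an extension of $\mathcal O_Z$ by $T_\theta$. The sections $\xi$ of $\mathcal T_\theta$ with $\xi(\theta)=1$ form the torsor $J$. In particular*
$$\Omega_{Z/K_0}=L_\theta\oplus L_w,$$
*and the Kodaira–Spencer class is $([J],0)$.*

**Proof.** Let $S\subset Z$ be open. A section $\xi\in\mathcal T(S)$ is the same as a function $a=\xi(\theta)$ together with a deformation of the universal shtuka to $S[\varepsilon]$, with zero $\theta+a\varepsilon$ and pole $w$. The level structure deforms uniquely.

The Frobenius of $S[\varepsilon]$ factors through $S$. So for every deformation $\widetilde E$ of $E$, the module $\tau\widetilde E$ is canonically the constant deformation of $\tau E$. Deforming the shtuka therefore amounts to deforming, independently, the two modifications of this constant module. This gives the decomposition.

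The deformations at $w$ are those of $\ell_w$ inside a constant bundle, and they form $T_w$. The deformations at $\theta+a\varepsilon$ are the lifts of $\ell_\theta$ to the restriction of $\tau\mathcal E[\varepsilon]$ to $\{t=\theta+a\varepsilon\}$. For $a=0$ they form $T_\theta$, and for $a=1$ they form $J$. ∎

### 1.3. The partial Frobenius morphism

**1.3.1.** Given a point of $Z(S)$, let $E''$ be the pushout of $\varphi:\tau E\to E'$ and $\tau j:\tau E\to\tau E'$. Because $w$ is an $\mathbb F_p$-point, the cokernel of $\tau j$ is again supported on $w\times S$. So
$$E'\to E''\leftarrow\tau E'$$
is a shtuka with zero $\theta$ and pole $w$. Its first map is $\tau j$ near $w$, and its second map is $\varphi$ near $\theta$. We transport the level structure by $j$. This defines a morphism $\Phi:Z\to Z$ over $K_0$, which is Drinfeld's partial Frobenius morphism at the pole.

**Lemma 1.3.2.**

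*(a) The morphism $\Phi$ is finite and is bijective on $Z(k)$.*

*(b) We have $\Phi^*L_\theta\simeq L_\theta$ and $\Phi^*L_w\simeq L_w^{p}$.*

*(c) The component of $d\Phi:\mathcal T\to\Phi^*\mathcal T$ in $\Phi^*T_w$ is zero.*

**Proof.** Inside $E''$ we have $\tau E=E'\cap\tau E'$. Over the perfect field $k$, this recovers a shtuka from its image. So $\Phi$ is injective on $Z(k)$, and it is finite because it is proper. It maps each component of $Z_k$ onto a component. By injectivity it permutes the components, which proves (a).

The modification at $\theta$ is unchanged by $\Phi$, while $j_w$ is replaced by $(\tau j)_w=\operatorname{Frob}^*j_w$. This proves (b). Over $S[\varepsilon]$, the modification $\tau j$ is a constant deformation. This proves (c). ∎

## 2. The line bundle $L_\theta$ is positive on every curve

The main result of this section is Proposition 2.4.1. In Sections 2 and 3, a *curve* is a smooth projective connected curve $C$ over $k$. Given $f:C\to Z_k$, we use the same letters for objects on $Z$ and for their pullbacks, and $\deg$ means the degree on $C$.

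### 2.1. Reminders on semistable bundles

**2.1.1.** We use two standard theorems about vector bundles on a curve $C$.

(a) Semistability and geometric stability are open conditions in families [HL, Proposition 2.3.1].

(b) Let $O$ be a discrete valuation ring over $k$ with residue field $k$. Let $\mathcal F$ be a vector bundle on $C_O$ with semistable generic fibre. Then $\mathcal F$ has a locally free subsheaf with the same generic fibre and with semistable special fibre. This is Langton's theorem [Lgt]; see also [HL, Theorem 2.B.1].

**2.1.2.** We also use three elementary facts.

(a) Frobenius pullback multiplies degrees by $p$. So it preserves the property of not being stable, and the property of not being semistable.

(b) A semistable bundle of rank $2$ and degree $0$ which is not stable is an extension of two line bundles of degree $0$. So all its Frobenius pullbacks are semistable.

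(c) A non-zero map between semistable bundles of degree $0$ is non-zero at every point. Indeed, its image has degree $\ge0$ and the saturation of the image has degree $\le0$, so the image is a subbundle.

**2.1.3.** Let $f:C\to Z_k$ be a morphism. The degree of $E_x$ does not depend on $x\in X(k)$, and $E_x$ is trivial for $x\in N(k)$. The same holds for $E'$ and $\tau E$. Hence all the bundles $E_x$, $\mathcal E_x$, $\mathcal E'_x$ and $(\tau\mathcal E)_x$ have degree $0$. It follows that
$$\deg L_\theta=2\deg\ell_\theta,\qquad\deg L_w=2\deg\ell_w.$$
It also follows that the cokernels of $\varphi:\tau\mathcal E\to\mathcal E'$ and $j:\mathcal E\to\mathcal E'$ have degrees $\deg\ell_\theta$ and $-\deg\ell_w$ respectively.

Since $\mathcal E_x$ is trivial for $x\in N(k)$, 2.1.1 (a) shows that
$$\mathcal E_x\text{ is semistable for all but finitely many }x\in X^\circ(k).\tag{2.1}$$

### 2.2. The canonical bundle is ample

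**Proposition 2.2.1.** *The line bundle $L_\theta\otimes L_w$ is ample on $Z$.*

**Proof.** Write $E(m)=E\otimes\mathcal O_X(mw)$. Choose $m$ such that, over every point of $Z$, the bundle $E(m)$ is globally generated and has no $H^1$. Then choose $N'\supset N$ in $X^\circ\smallsetminus\{w\}$ such that, over every point of $Z$, the bundle $E(m)(-N')$ has no $H^0$.

Let $Z'\to Z$ be the finite étale cover of level $N'$, and let $\pi:X\times Z'\to Z'$ be the projection. Restriction to $N'$ and the level structure make $V=\pi_*E(m)$ a subbundle of a trivial bundle. So $V^\vee$ and $A=\det V^\vee$ are globally generated.

Let $f:C\to Z'_k$ be a morphism from a curve. For a coherent sheaf $F$ on $X\times C$, put $\delta(F)=-\deg R\pi_*F$. Since $\deg E_w=0$, we have $\deg A=\delta(E)$. By base change, $\delta(\tau E)=p\,\delta(E)$. Computing $\delta(E')$ from $j$ and from $\varphi$ with 2.1.3, we get
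$$\delta(E)+\deg L_w=\delta(E')=p\,\delta(E)-\deg L_\theta.$$
So $L_\theta\otimes L_w$ is numerically equivalent to $A^{p-1}$ on $Z'_k$. It remains to show that $A$ is ample. As $A$ is globally generated, it is enough to show that $\deg A=0$ forces $f$ to be constant.

Suppose that $\deg A=0$. Then $V^\vee$ is globally generated of degree $0$ on $C$, hence trivial. The surjection $\pi^*V\to E(m)$ thus defines a morphism from $X\times C$ to a Grassmannian. This morphism contracts each $\{x\}\times C$, because $\deg E_x=0$. So $E$ is the pullback of a bundle on $X_k$, and so is $\tau E$.

Since $H^0(C,\mathcal O_C)=k$, the action of $\mathcal D$, the map $j^{-1}\varphi:\tau E\to E(1)$ and the level structure also come from $X_k$. These data determine $E'$. Hence $f$ is constant. ∎

### 2.3. The Hasse invariant at the constant leg

**2.3.1.** Near $w$, the map $u=t\,j^{-1}\varphi:\tau\mathcal E\to\mathcal E$ is regular. Its restriction
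$$u_w:\operatorname{Frob}^*\mathcal E_w\to\mathcal E_w$$
has kernel $\ell_w$, and its image is the line subbundle $\lambda=\operatorname{Ker}j_w$. Let $h:\operatorname{Frob}^*\lambda\to\lambda$ be the restriction of $u_w$.

**Lemma 2.3.2.** *For every $f:C\to Z_k$ we have $\deg L_w\ge0$. Equality holds if $h$ vanishes nowhere on $C$ or vanishes everywhere on $C$.*

**Proof.** We have $\deg\lambda=-\deg\ell_w$. So $h$ is a section of a line bundle of degree $(p-1)\deg\ell_w$. This proves the lemma when $h\ne0$. If $h=0$, then $\operatorname{Frob}^*\lambda=\ell_w$. So $-p\deg\ell_w=\deg\ell_w$, and $\deg\ell_w=0$. ∎

### 2.4. Positivity at the generic leg

**Proposition 2.4.1.** *For every non-constant $f:C\to Z_k$, we have $\deg L_\theta>0$.*

The proof rests on the next lemma, which uses that $\theta$ is transcendental.

**Lemma 2.4.2.** *For every $f:C\to Z_k$, the bundle $\mathcal E_\theta$ is semistable. If it is not stable, then the generic member of the family $(\mathcal E_x)$ is not geometrically stable.*

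**Proof.** Suppose that $\mathcal E_\theta$ is not semistable. By (1.2) and 2.1.2 (a), no $\mathcal E_{\theta_n}$ with $n\ge0$ is semistable. This contradicts (2.1).

In the same way, if $\mathcal E_\theta$ is not stable, the open set where $\mathcal E_x$ is geometrically stable misses infinitely many points of $X^\circ_k$. So it is empty. ∎

**Proof of Proposition 2.4.1.** The bundle $\mathcal E_\theta=\mathcal E'_\theta$ has a quotient line bundle of degree $\deg\ell_\theta$, namely the cokernel of $\varphi$. By Lemma 2.4.2, $\deg\ell_\theta\ge0$. Suppose that $\deg\ell_\theta=0$. We will show that $\deg L_w=0$, which contradicts Proposition 2.2.1.

Under this assumption $\mathcal E_\theta$ is not stable. So the generic member of the family is semistable but not geometrically stable. Let $O=k[t]_{(t)}$, and note that $\tau$ acts on sheaves over $C_O$. By 2.1.1 (b), there are a vector bundle $\mathcal G$ on $C_O$ and an integer $a\ge0$ such that
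$$t^a\mathcal E\subset\mathcal G\subset\mathcal E$$
and $\mathcal G_w$ is semistable. The bundle $\mathcal G_w$ has degree $0$, and it is not stable by 2.1.1 (a). By 2.1.2 (b), all its Frobenius pullbacks are semistable.

Put
$$u_n=u\circ\tau u\circ\cdots\circ\tau^{n-1}u:\ \tau^n\mathcal E\to\mathcal E.$$
For $c\in C(k)$, let $v_n(c)$ be the largest integer $v$ such that, on $\operatorname{Spec}O\times\{c\}$, the map $u_n$ sends $\tau^n\mathcal E$ into $t^v\mathcal E$. Define $v'_n(c)$ in the same way, with $\mathcal G$ in place of $\mathcal E$. Then $|v_n(c)-v'_n(c)|\le a$.

We claim that $v'_n(c)$ does not depend on $c$. Let $b$ be the largest integer such that $t^{-b}u_n$ sends $\tau^n\mathcal G$ into $\mathcal G$ on $C_O$. Modulo $t$, this gives a non-zero map $(\operatorname{Frob}^n)^*\mathcal G_w\to\mathcal G_w$. By 2.1.2 (c), it is non-zero at every point. So $v'_n(c)=b$ for all $c$, as claimed. Consequently
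$$|v_n(c)-v_n(c')|\le2a\qquad\text{for all }n\text{ and all }c,c'\in C(k).\tag{2.2}$$

If $h(c)\ne0$, then $u_n$ modulo $t$ is non-zero at $c$ on $(\operatorname{Frob}^n)^*\lambda$. So $v_n(c)=0$ for all $n$. If $h(c)=0$, then $u_w\circ\operatorname{Frob}^*u_w$ vanishes at $c$. So $v_2(c)\ge1$, and therefore $v_{2n}(c)\ge n$ for all $n$.

By (2.2), these two cases cannot both occur. Hence $h$ vanishes nowhere or everywhere on $C$, and Lemma 2.3.2 gives $\deg L_w=0$. ∎

**Corollary 2.4.3.** *Let $f:C\to Z_k$ be non-constant. For every $n\ge1$, the bundle $(\operatorname{Frob}^n)^*\mathcal E_{\theta_{-n}}$ is not semistable. Moreover, $\mathcal E_x$ is stable for all but finitely many $x\in X^\circ(k)$.*

**Proof.** By (1.2), the first bundle is $(\tau\mathcal E)_\theta$, and $\ell_\theta$ is a subbundle of positive degree. For large $n$, the bundle $\mathcal E_{\theta_{-n}}$ is semistable by (2.1). It is then stable by 2.1.2 (b). We conclude by 2.1.1 (a). ∎

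## 3. The surface receives no abelian or constant variety

In this section we establish properties 2 and 3 of Theorem A for the whole of $Z$.

### 3.1. Abelian varieties

**3.1.1.** Let $x\in X^\circ(\mathbb F_{p^d})$ with $x\ne0$. By (1.1), we have $\mathcal E_x\simeq(\operatorname{Frob}^d)^*\mathcal E_x$ on $Z_k$. By [Kat, Proposition 4.1.1], a vector bundle with such an isomorphism comes from an étale local system of $\mathbb F_{p^d}$-vector spaces. So there is a local system $\mathbb L_x$ of rank $2$ on $Z_k$ with
$$\mathcal E_x\simeq\mathbb L_x\otimes_{\mathbb F_{p^d}}\mathcal O_{Z_k}.$$

**Proposition 3.1.2.** *For every non-constant $f:C\to Z_k$, the image of $\pi_1(C)$ in the fundamental group of the corresponding component of $Z_k$ is not abelian. In particular, $C$ has genus at least $2$, and every rational map from an abelian variety to $Z_k$ is constant.*

**Proof.** Suppose that the image is abelian. For every $x$ as in 3.1.1, the monodromy of $\mathbb L_x$ on $C$ then has a common eigenvector over $\overline{\mathbb F}_p$. This gives a line subbundle of $\mathcal E_x$ of finite order. So $\mathcal E_x$ is not stable for infinitely many $x$, contrary to Corollary 2.4.3. Curves of genus at most $1$ have abelian fundamental group, so they are excluded.

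Let $A$ be an abelian variety, and let $g:A\dashrightarrow Z_k$ be a non-constant rational map. It is defined on an open set $U$ whose complement has codimension at least $2$. By purity of the branch locus, $\pi_1(U)=\pi_1(A)$, which is abelian.

Choose a smooth connected affine curve $C^\circ\to U$ on which $g$ is not constant. Let $C$ be its smooth completion and $f:C\to Z_k$ the induced morphism. Since $\pi_1(C^\circ)\to\pi_1(C)$ is surjective, the image of $\pi_1(C)$ lies in the image of $\pi_1(U)$. This contradicts the first assertion. ∎

### 3.2. Constant varieties

**Proposition 3.2.1.** *Let $W$ be a variety over $\overline{\mathbb F}_p$. Every rational map $W_k\dashrightarrow Z_k$ is constant.*

**Proof.** Suppose that there is a non-constant one. Since $W(\overline{\mathbb F}_p)$ is dense in $W_k$, there are two $\overline{\mathbb F}_p$-points in the domain of definition with different images. Join them by an irreducible one-dimensional subvariety of $W$, and let $C_0$ be its smooth projective model. We obtain a non-constant morphism $f:C=(C_0)_k\to Z_k$.

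Let $M$ be the coarse moduli space of stable bundles of rank $2$ and degree $0$ on $C_0$ [Ses]. It is a quasi-projective scheme over $\overline{\mathbb F}_p$. The set $M(k)$ is the set of isomorphism classes of such bundles on $C$, compatibly with the action of $\operatorname{Aut}(k/\overline{\mathbb F}_p)$. By Corollary 2.4.3, the map $x\mapsto\mathcal E_x$ defines a morphism $\mu:U\to M_k$ on a dense open set $U\subset X^\circ_k$.

Let $x\ne0$ be a point of $U$ which is algebraic over $\mathbb F_p$. We have $\pi_1(C)=\pi_1(C_0)$ because $C_0$ is proper. So $\mathbb L_x$ descends to $C_0$, and $\mu(x)\in M(\overline{\mathbb F}_p)$. Thus the $\overline{\mathbb F}_p$-points are dense in the graph of $\mu$. The closure of the graph is therefore stable under every $\sigma\in\operatorname{Aut}(k/\overline{\mathbb F}_p)$, and
$$\mu(\sigma y)=\sigma\mu(y)\qquad\text{whenever }y,\ \sigma y\in U(k).\tag{3.1}$$

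Choose $n\ge1$ such that $y=\theta_{-n}$ lies in $U$. Let $a\in\overline{\mathbb F}_p^{\times}$ be such that $y+a\in U$; this excludes only finitely many $a$. Since $y$ is transcendental, there is an automorphism $\sigma$ with $\sigma y=y+a$.

By (3.1), $\mathcal E_{y+a}$ is the $\sigma$-conjugate of $\mathcal E_y$. By Corollary 2.4.3, the bundle $(\operatorname{Frob}^n)^*\mathcal E_{y+a}$ is then not semistable. None of the points $(y+a)^{p^i}$ is equal to $0$ or $\theta$. So (1.1) identifies this bundle with $\mathcal E_{\theta+a^{p^n}}$. Letting $a$ vary, we contradict (2.1). ∎

### 3.3. The Kodaira–Spencer class

**Proposition 3.3.1.** *For every non-constant $f:C\to Z_k$, the torsor $f^*J$ is non-trivial.*

**Proof.** Put $z=t-\theta$. Near $\theta$, the sheaf $z\mathcal E'$ consists of the sections of $\tau\mathcal E$ whose reduction modulo $z$ lies in $\ell_\theta$.

Suppose that $\ell_\theta$ lifts to a line subbundle $\widetilde\ell$ of $\tau\mathcal E/z^2$ over $C$. Given a local section $s$ of $\ell_\theta$, choose a local section $\widetilde s$ of $\tau\mathcal E$ which lifts $s$ and lies in $\widetilde\ell$ modulo $z^2$. Two such choices differ by a section of $z^2\mathcal E'$. So $s\mapsto z^{-1}\widetilde s$ is a well-defined $\mathcal O_C$-linear map
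$$\ell_\theta\to\mathcal E'/z\mathcal E'=\mathcal E_\theta.$$
It is injective, because $z^2\mathcal E'\subset z\,\tau\mathcal E$. But $\deg\ell_\theta>0$ by Proposition 2.4.1, and $\mathcal E_\theta$ is semistable of degree $0$ by Lemma 2.4.2. This is a contradiction. ∎

## 4. The rational points are dense

We first produce a separable point with infinite orbit under $\Phi$. We then show that every infinite orbit is dense in a component.

### 4.1. Rational points in the image of $\Phi$

**4.1.1.** Let $K\subset k$ be a separable extension of $K_0$. Let $\partial$ be the derivation of $K$ with $\partial\theta=1$. Its kernel is $K^p$.

For $P\in Z(K)$, the map $g\mapsto\partial(g(P))$ is a vector $\partial P\in P^*\mathcal T$. We write $\partial_wP$ for its component in $P^*T_w$.

**Lemma 4.1.2.** *A point $P\in Z(K)$ lies in $\Phi(Z(K))$ if and only if $\partial_wP=0$.*

**Proof.** The condition is necessary by Lemma 1.3.2 (c).

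Conversely, suppose that $\partial_wP=0$. The deformation $\partial P$ is the base change of the shtuka $P$ along the map $K\to K[\varepsilon]$, $a\mapsto a+\varepsilon\,\partial a$. So the hypothesis says that the subspace
$$\operatorname{Im}(E_w\to E'_w)\subset E'_w=\operatorname{Frob}^*E_w$$
is stable under the canonical connection of $\operatorname{Frob}^*E_w$. By Cartier descent, it equals $\operatorname{Frob}^*H$ for a unique subspace $H\subset E_w$. This subspace is stable under $\mathcal D$.

Let $E^-\subset E$ be the inverse image of $H$. Then $j^{-1}\varphi$ maps $\tau E^-$ into $E$, isomorphically near $w$. So $E^-\to E\leftarrow\tau E^-$, with the induced level structure, is a point of $Z(K)$. Its image under $\Phi$ is $P$. ∎

**Lemma 4.1.3.** *Let $K_0^s$ be the separable closure of $K_0$ in $k$. Some point of $Z(K_0^s)$ has infinite orbit under $\Phi$.*

**Proof.** By Proposition 1.2.2, $L_w$ is a direct summand of $\Omega_{Z/\mathbb F_p}$. Choose a non-empty open set $V\subset Z$ with an étale morphism $(y_1,y_2):V\to\mathbb A^2_{K_0}$ and with a generator
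$$\alpha=a_0\,d\theta+a_1\,dy_1+a_2\,dy_2$$
of $L_w$. For $P\in V(K_0^s)$, the condition $\partial_wP=0$ reads
$$a_0(P)+a_1(P)\,\partial(y_1(P))+a_2(P)\,\partial(y_2(P))=0.$$

The pairs $(y,\partial y)$ with $y\in K_0^s$ are dense in $\mathbb A^2_k$, since they include all the pairs $(b^p+\theta c^p,c^p)$ with $b,c\in K_0^s$. Étale morphisms are open and have separable fibres. So the points $\big(P,\partial(y_1(P)),\partial(y_2(P))\big)$ with $P\in V(K_0^s)$ are dense in $(V\times\mathbb A^2)_k$. Since $\alpha\ne0$, some $P$ satisfies $\partial_wP\ne0$.

By Lemma 4.1.2, this point is not in $\Phi(Z(K_0^s))$, so it is not periodic. As $\Phi$ is injective on $Z(k)$, its orbit is infinite. ∎

### 4.2. Infinite orbits are dense

**Lemma 4.2.1.** *Let $Y$ be a component of $Z_k$, and let $m\ge1$ be such that $\Phi^m(Y)=Y$. Every infinite orbit of $\Phi^m$ in $Y(k)$ is Zariski dense in $Y$.*

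**Proof.** Suppose that the closure of an infinite orbit has dimension $1$. By Lemma 1.3.2 (a), $\Phi^m$ permutes its one-dimensional components. So some power $\Phi^n$ preserves one of them, and induces a non-constant endomorphism of its normalization $C$.

Let $d$ be the degree of this endomorphism. Lemma 1.3.2 (b) gives $d\deg L_\theta=\deg L_\theta$. So $d=1$ by Proposition 2.4.1. By Proposition 3.1.2, $C$ has genus at least $2$, so this automorphism has finite order. The orbit therefore contains a periodic point, and is finite. This is a contradiction. ∎

**Theorem 4.2.2.** *There exist a finite separable extension $K$ of $K_0$ and a geometrically connected component $Y$ of $Z_K$ which has properties 1–4 of Theorem A.*

**Proof.** Take a point $P$ as in Lemma 4.1.3. Let $K$ be a finite separable extension over which $P$ is defined, and let $Y$ be the component of $Z_K$ containing $P$. It is geometrically connected because it has a rational point. Choose $m\ge1$ with $\Phi^m(Y)=Y$, and let $\Phi_Y$ be the restriction of $\Phi^m$ to $Y$.

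The orbit of $P$ under $\Phi_Y$ is infinite and lies in $Y(K)$. It is dense by Lemma 4.2.1, which gives property 4. Property 2 follows from Propositions 3.1.2 and 3.2.1. Property 3 follows from Propositions 1.2.2 and 3.3.1.

The canonical bundle is ample by Proposition 2.2.1. The cotangent bundle $L_\theta\oplus L_w$ is nef by Lemma 2.3.2 and Proposition 2.4.1. Since $L_\theta$ is positive on every curve and $L_\theta\otimes L_w$ is ample, we have
$$c_1^2-c_2=L_\theta\cdot(L_\theta+L_w)+L_w^2>0.$$
So the cotangent bundle is big. This gives property 1. ∎

## 5. The rational points form finitely many orbits

In this section, $K'$ is any finite separable extension of $K_0$. For a line bundle $L$ on a projective $K'$-scheme, $h_L$ denotes a logarithmic Weil height on its $K'$-points.

### 5.1. Heights of derivatives

**5.1.1.** Let $\mathcal F$ be a direct summand of $\Omega_{Z/\mathbb F_p}$, and let $\mathbb P(\mathcal F)$ be the bundle of its rank one quotients. Let $P\in Z(K')$. If the restriction of $\partial P$ to $P^*\mathcal F$ is non-zero, it defines a point $P_{\mathcal F}\in\mathbb P(\mathcal F)(K')$ above $P$. The following inequality is classical.

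**Lemma 5.1.2.** *The height $h_{\mathcal O(1)}(P_{\mathcal F})$ is bounded above independently of $P$.*

**Proof.** Let $B$ be the smooth projective model of $K'$, and let $\mathcal Z\to B$ be a projective model of $Z_{K'}$. Since $K'/K_0$ is separable, $\mathcal F$ gives a subsheaf of $\Omega_{\mathcal Z/\mathbb F_p}$ on the generic fibre. Extend it to a coherent subsheaf $\mathfrak F$. We compute heights with the model $(\mathbb P(\mathfrak F),\mathcal O(1))$.

The point $P$ extends to a section $s:B\to\mathcal Z$. The image of
$$s^*\mathfrak F\to s^*\Omega_{\mathcal Z/\mathbb F_p}\to\Omega_{B/\mathbb F_p}$$
is an invertible subsheaf $\mathcal L$. The surjection $s^*\mathfrak F\to\mathcal L$ is the section of $\mathbb P(\mathfrak F)$ which extends $P_{\mathcal F}$. So the height is $\deg\mathcal L\le\deg\Omega_{B/\mathbb F_p}$. ∎

**Lemma 5.1.3.** *On $\mathbb P(\mathcal T_\theta^\vee)$, the line bundle $H=\mathcal O(1)\otimes L_w$ is ample.*

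**Proof.** We work over $k$. By Proposition 1.2.2, the section $d\theta$ of $\mathcal O(1)$ vanishes along the divisor $\Delta=\mathbb P(L_\theta)\simeq Z$, and the complement of $\Delta$ is $J$. The restriction $H|_\Delta=L_\theta\otimes L_w$ is ample. Since $L_w$ is nef, $H$ is also non-negative on curves not contained in $\Delta$. So $H$ is nef.

The torsor $J$ is affine over $Z$, so Proposition 3.3.1 shows that it contains no complete curve. Let $V\not\subset\Delta$ be a closed subvariety of dimension $d\ge1$. Then $\Delta\cap V$ is a non-zero effective divisor on $V$, and
$$H^d\cdot V=H^{d-1}\cdot(\Delta\cap V)+H^{d-1}\cdot L_w\cdot V>0.$$
For $V\subset\Delta$ we also have $H^d\cdot V>0$. We conclude by the Nakai–Moishezon criterion. ∎

### 5.2. Descent along $\Phi$

**Proposition 5.2.1.** *For every real number $c$, the set*
$$S_c=\{P\in Z(K'):h_{L_w}(P)\le c\}$$
*is finite. For $c$ large enough, $Z(K')=\bigcup_{n\ge0}\Phi^n(S_c)$.*

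**Proof.** Take $\mathcal F=\mathcal T_\theta^\vee$. It contains $d\theta$, so $P_{\mathcal F}$ is defined for every $P\in Z(K')$. By Lemma 5.1.2,
$$h_H(P_{\mathcal F})\le h_{L_w}(P)+O(1).$$
By Lemma 5.1.3 and Northcott's theorem, $S_c$ is finite.

Now take $\mathcal F=L_w$. Lemma 5.1.2 says that $h_{L_w}(P)$ is bounded above on the set of points with $\partial_wP\ne0$. So if $c$ is large, Lemma 4.1.2 shows that every $P\notin S_c$ is of the form $\Phi(Q)$ with $Q\in Z(K')$. By Lemma 1.3.2 (b),
$$h_{L_w}(\Phi(Q))=p\,h_{L_w}(Q)+O(1).\tag{5.1}$$
After increasing $c$, we therefore have $h_{L_w}(Q)\le h_{L_w}(P)-1$. Repeating this step, we reach $S_c$. ∎

**Theorem 5.2.2.** *Let $K$, $Y$ and $\Phi_Y$ be as in the proof of Theorem 4.2.2, and let $K'$ be a finite separable extension of $K$. Then $Y(K')$ is the union of a finite set and of $r$ pairwise disjoint infinite forward orbits of $\Phi_Y$, for some integer $r\ge1$. For any ample height $h$,*
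$$\#\{P\in Y(K'):h(P)\le T\}=\frac{r}{m\log p}\,\log T+O(1).$$

**Proof.** The morphism $\Phi^m$ preserves $Y$ and its complement in $Z_K$. By Proposition 5.2.1, $Y(K')$ is the union of the forward $\Phi_Y$-orbits of the finite set $Y\cap\bigcup_{0\le i<m}\Phi^i(S_c)$, for large $c$. Since $\Phi_Y$ is injective, two infinite forward orbits are disjoint or nested. This gives the first assertion, with $r\ge1$ by Theorem 4.2.2.

Let $P$ have infinite orbit. By (5.1), there is a real number $\gamma$ with
$$h_{L_w}(\Phi_Y^nP)=\gamma\,p^{mn}+O(1).$$
We have $\gamma>0$, because all the sets $S_c$ are finite. By Lemma 1.3.2 (b), $h_{L_\theta}(\Phi_Y^nP)=O(n)$.

As $L_\theta\otimes L_w$ is ample, $h(\Phi_Y^nP)$ lies between two positive multiples of $p^{mn}$ for large $n$. So each of the $r$ orbits contributes $\log T/(m\log p)+O(1)$ points. ∎
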